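\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Fcal}{\mathcal F}
\newcommand{\Wcal}{\mathcal W}
\newcommand{\bnu}{\boldsymbol{\nu}}
\newcommand{\mass}{\mathsf m}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\inj}{\operatorname{inj}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Pseudolocality and Strong Uniqueness]{Fisher Information, Pseudolocality, and Strong Uniqueness for Complete Ricci Flows}
\author{Claude}
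\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Perelman's entropy monotonicity and his pseudolocality theorem hold on every complete Ricci flow, with no bound on the curvature. We deduce strong uniqueness in all dimensions. A complete Ricci flow starting at Euclidean space is static, which answers a question of B.-L.~Chen. More generally, Shi's solution is the only complete solution if the initial metric has bounded curvature and the injectivity radius of its universal cover decays no faster than the reciprocal of the distance. A solution with \(|\Rm|\le A/t\) and \(\inj\ge\sqrt t/A\) is also the only complete solution with its initial metric, whose curvature may be unbounded.

The proofs write the Fisher information of a conjugate heat flow as a supremum of linear functionals. This transfers Perelman's monotonicity to the forward heat equation, for which completeness alone gives a maximum principle.
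\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let \((M^n,g_t)_{t\in[0,T]}\) be a Ricci flow, smooth on \(M\times[0,T]\). We call it \emph{complete} if every \(g_t\) is a complete metric. Nothing is assumed about the size of the curvature. Let \(K(x,t;y,s)\) be the minimal heat kernel, and write
\[
 d\nu_{x,t;s}=K(x,t;\cdot,s)\,dg_s,\qquad
 (P_{s,t}\phi)(x)=\int_M\phi\,d\nu_{x,t;s}.
\]

The linear heat equation on \(\R^n\) has nonzero solutions with zero initial data, because heat can enter from spatial infinity. The \emph{strong uniqueness problem} asks whether curvature can enter a complete Ricci flow in the same way. Shi \cite{Shi} constructed a solution of bounded curvature from any complete metric of bounded curvature, and Chen and Zhu \cite{ChenZhu} proved that it is unique in that class. Completeness alone suffices for uniqueness on surfaces (Topping \cite{ToppingUnique}) and for three-dimensional initial metrics of bounded nonnegative sectional curvature (Chen \cite{Chen}). Chen asked whether the same is true for \(\R^n\) with \(n\ge4\), and whether Perelman's pseudolocality theorem \cite[\S10]{Perelman} holds for general complete flows; see also Topping's survey \cite{ToppingICM}. Pseudolocality was extended to complete flows of bounded curvature by Chau, Tam and Yu \cite{CTY}, and to Ricci shrinkers by Li and Wang \cite{LiWang}. The uniqueness theorems that we know of in higher dimensions restrict the curvature of both solutions. Examples are the quadratic growth condition of Kotschwar \cite{Kotschwar} and the bound \(|\Rm|\le C/t\) of Lee \cite{Lee}.

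In this paper we answer both questions affirmatively. On every complete Ricci flow, Perelman's entropy satisfies
\begin{equation}\label{eq:intro-nu}
 \bnu(M,g_t,\tau)\ge\bnu(M,g_0,\tau+t),
\end{equation}
and a local form of this inequality holds as well (Theorem~\ref{thm:local-entropy}). The pseudolocality theorem holds with no curvature hypothesis on the flow (Theorem~\ref{thm:pseudolocality}). Consequently a complete solution \(\tilde g_t\) is the \emph{only} complete solution with its initial metric in each of the following cases (Theorems~\ref{thm:unique-bounded} and~\ref{thm:unique-scaling}):
\begin{enumerate}
\item \(\tilde g_t\) has bounded curvature, and \(\inj(x)\ge c/(1+d(x_0,x))\) on the universal cover of the initial metric;
\item \(|\Rm_{\tilde g_t}|\le A/t\) and \(\inj(\tilde g_t)\ge\sqrt t/A\).
\end{enumerate}

Our starting point is the work of Chow and Koirala \cite{CK}. They call \((x,t)\) the \emph{source} variable of the heat kernel and \((y,s)\) the \emph{target} variable. On closed flows they study the Fisher metric
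\[
 g^F_\tau=2\tau\int_M d_x\log K\otimes d_x\log K\,d\nu_{x,t;s},\qquad \tau=t-s,
\]
which is the Fisher information of \(K\) in the source. Perelman's entropy involves the Fisher information in the target. On a complete flow the two variables behave very differently. The Laplacian comparison for the distance \cite[Lemma~8.3]{Perelman} is one-sided. As Chen \cite{Chen} observed, it gives a maximum principle for \(\Box=\partial_t-\Delta\), the operator in the source. It has the wrong sign for \(\Box^*=-\partial_t-\Delta+R\), the operator in the target, on which Perelman's proofs depend.

We avoid \(\Box^*\) by using the classical variational description of Fisher information. On a closed flow it reads
\begin{align}
 \frac1{2\tau}\,g^F_\tau(V,V)&=\sup_\phi\,\bigl\{2\nabla_VP_{s,t}\phi-P_{s,t}(\phi^2)\bigr\}(x),\label{eq:dual-source}\\
 \int_M|\nabla_y\log K|^2\,d\nu_{x,t;s}&=\sup_\phi\,P_{s,t}\bigl(-2\Delta\phi-|\nabla\phi|^2\bigr)(x).\label{eq:dual-target}
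\end{align}
Both right-hand sides involve only the forward heat flow. The first leads to the bound \(g^F_\tau\le g_t\) of Bamler \cite[Proposition~4.2]{Bamler}; compare \cite[\S5]{CK}. For the second we use the fact that, if \(\Box\phi=0\) and \(\partial_t\tau=-1\), then
\begin{equation}\label{eq:intro-square}
 \Box\Bigl(\tau^2R-2\tau\Delta\phi-|\nabla\phi|^2-\frac n2\tau\Bigr)
 =2\Bigl|\tau\Ric-\nabla^2\phi-\frac12g\Bigr|^2 .
\end{equation}
This identity is not new. Versions of it occur in the optimal transport calculus of Lott \cite{Lott}, which follows Topping \cite{ToppingL}, in the Laplacian estimate of Bamler and Zhang \cite[\S3]{BZ}, and in the work of Flaim and Hupp \cite{FH}. Our observation is that a small perturbation of \eqref{eq:intro-square} is coercive enough for Chen's maximum principle, and that \eqref{eq:dual-target} then yields Perelman's monotonicity on any complete flow.

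We then localize the entropy. The local functional and its use for pseudolocality are due to B.~Wang \cite{WangA,WangB}, whose argument relies on Perelman's pointwise Harnack inequality. We do not have that inequality. Instead we cut off the conjugate heat flow at a sequence of dyadic times, with summable errors. Finally, the uniqueness theorems follow from pseudolocality by an induction on shrinking balls in the manner of Hochard \cite{Hochard} and Simon and Topping \cite{ST}.

The paper is organized as follows. Section~\ref{sec:fisher} treats the Fisher information and Section~\ref{sec:entropy} the local entropy. Section~\ref{sec:pseudolocality} states the pseudolocality theorem and Section~\ref{sec:uniqueness} the uniqueness theorems. The longer proofs are collected in Section~\ref{sec:proofs}.

\section{Fisher information on a complete Ricci flow}\label{sec:fisher}

Throughout, \(M\) is connected, \(n\ge2\), and \((M,g_t)_{t\in[0,T]}\) is a complete Ricci flow. We write \(B_t(x,r)\) for the balls of \(g_t\).

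\subsection{The forward heat flow}

The kernel \(K\) is the increasing limit of the Dirichlet heat kernels of an exhaustion of \(M\) by smooth precompact domains \(\Omega_j\). It is smooth and positive; see \cite[Chapter~24]{RF3}. For \(\phi\in C_c^\infty(M)\), the function \(P_{s,t}\phi\) is a bounded smooth solution of the heat equation on \(M\times[s,T]\). Part (a) of the next lemma is due to Chen \cite{Chen}, and the other parts follow by his method.

\begin{lemma}\label{lem:basic}
On a complete Ricci flow:
\begin{enumerate}
\item[(a)] \(R\ge-n/(2t)\) for \(t>0\).
\item[(b)] \(P_{s,t}1=1\).
\item[(c)] If \(q\) is smooth and bounded below on \(M\times[s,t]\) and \(\Box q\ge0\), then \(q(\cdot,t)\ge P_{s,t}\,q(\cdot,s)\).
\item[(d)] If \(\phi\in C^\infty_c(M)\), then \(|\nabla P_{s,t}\phi|\) is bounded on \(M\times[s,T]\).
\end{enumerate}
\end{lemma}

\begin{proof}
See \S\ref{subsec:max}.
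\end{proof}

\begin{remark}
If \(\phi\) is a heat flow starting in \(C_c^\infty(M)\) at time \(s\), then \(\phi^2+2(t-s)|\nabla\phi|^2\) is a bounded subsolution. By Lemma~\ref{lem:basic}(c) and \eqref{eq:dual-source}, the estimate \(g^F_\tau\le g_t\) therefore holds on every complete flow.
\end{remark}

\subsection{The square identity}

\begin{proposition}[Square identity]\label{prop:square}
Let \(\Box\phi=0\) and \(\partial_t\tau=-1\), and set
\begin{equation}\label{eq:Q}
 Q:=\tau^2R-2\tau\Delta\phi-|\nabla\phi|^2-\frac n2\tau .
\end{equation}
Then \(\Box Q=2|\tau\Ric-\nabla^2\phi-\frac12g|^2\).
\end{proposition}

\begin{proof}
Under the Ricci flow,
\begin{equation}\label{eq:bochner}
 \Box R=2|\Ric|^2,\qquad
 \Box\Delta\phi=2\langle\Ric,\nabla^2\phi\rangle,\qquad
 \Box|\nabla\phi|^2=-2|\nabla^2\phi|^2 .
\end{equation}
Hence \(\Box Q=2|\tau\Ric-\nabla^2\phi|^2-2(\tau R-\Delta\phi)+\frac n2\), which is the stated square.
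\end{proof}

\subsection{Monotonicity of the Fisher information}

Let \(0<b\le T\) and \(0\not\equiv w\in C_c^\infty(M)\). The \emph{conjugate heat flow} of \(u_b=w^2\) is
\[
 u_s(y):=\int_MK(x,b;y,s)\,u_b(x)\,dg_b(x),\qquad s<b .
\]
It is smooth up to time \(b\), is positive for \(s<b\), and solves \(\Box^*u=0\). By Lemma~\ref{lem:basic}(b), its mass \(\mass=\int u_s\,dg_s\) is constant. For a density \(u=v^2\) at a given time we set
\[
 \Fcal(u):=\int_M\bigl(4|\nabla v|^2+Rv^2\bigr)\,dg
 =\int_M\Bigl(\frac{|\nabla u|^2}{u}+Ru\Bigr)dg .
\]

\begin{theorem}[Fisher information monotonicity]\label{thm:fisher}
Let \(\tau_b>0\) and \(\tau_s:=\tau_b+b-s\). For \(0<s<b\), the quantity \(\Fcal(u_s)\) is finite and
\begin{equation}\label{eq:fisher}
 \tau_s^2\,\Fcal(u_s)-\frac n2\mass\,\tau_s\le\tau_b^2\,\Fcal(u_b)-\frac n2\mass\,\tau_b .
\end{equation}
Consequently, for \(0<a<b\),
\begin{equation}\label{eq:fisher-integrated}
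 \tau_a\Fcal(u_a)+\int_a^b\Fcal(u_s)\,ds\le\tau_b\Fcal(u_b)+\frac n2\mass\log\frac{\tau_a}{\tau_b}.
\end{equation}
\end{theorem}

\begin{proof}
See \S\ref{subsec:fisher}.
\end{proof}

On a closed flow, \(\Fcal\) is the rate at which entropy is produced. We need one half of this identity, with a forward heat flow as a weight.

\begin{proposition}[Entropy production]\label{prop:production}
Let \(0<a<b\), let \(0\le H_a\in C^\infty_c(M)\), and put \(H_s=P_{a,s}H_a\). Then
\begin{equation}\label{eq:production}
 \int_MH_bu_b\log u_b\,dg_b-\int_MH_au_a\log u_a\,dg_a
 \le\int_a^b\!\!\int_M\Bigl(\frac{|\nabla u|^2}{u}+Ru\Bigr)H\,dg_s\,ds .
\end{equation}
\end{proposition}

\begin{proof}
See \S\ref{subsec:production}.
\end{proof}

\section{Monotonicity of the local entropy}\label{sec:entropy}

\begin{definition}[\cite{Perelman,WangA}]
For \(w\in C^\infty_c(M)\) with \(\int w^2dg=1\), let
\[
 \Wcal(g,w,\tau):=\tau\Fcal(w^2)-\int_Mw^2\log w^2\,dg-\frac n2\log(4\pi\tau)-n .
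\]
For an open set \(\Omega\), the \emph{local entropy} \(\bnu(\Omega,g,\tau)\) is the infimum of \(\Wcal(g,w,\tau')\) over all such \(w\) supported in \(\Omega\) and all \(\tau'\in(0,\tau]\).
\end{definition}

\begin{theorem}[Local entropy monotonicity]\label{thm:local-entropy}
Let \((M,g_t)_{t\in[0,T]}\) be a complete Ricci flow with \(T\le1\). Suppose that, for some \(x_0\in M\) and \(\Lambda\ge1\),
\begin{equation}\label{eq:central}
 \Ric\le\frac{(n-1)\Lambda}{t}\,g_t\quad\text{on }B_t(x_0,\sqrt t),\qquad 0<t\le T .
\end{equation}
There is \(C=C(n,\Lambda)\) such that, for all \(t\in(0,T]\), \(\tau\in(0,1]\), \(r>0\) and \(L\ge C\),
\[
 \bnu\bigl(B_t(x_0,r),g_t,\tau\bigr)\ge\bnu\bigl(B_0(x_0,r+L),g_0,\tau+t\bigr)-Ce^{-L/C}.
\]
\end{theorem}

\begin{proof}
See \S\ref{subsec:local-entropy}.
\end{proof}

\begin{corollary}
The inequality \eqref{eq:intro-nu} holds on every complete Ricci flow, for all \(t\in[0,T]\) and \(\tau>0\).
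\end{corollary}

\begin{proof}
Rescale so that \(T,\tau\le1\). By Lemma~\ref{lem:exhaustion} below, the balls in \eqref{eq:central} lie in one compact set, so \eqref{eq:central} holds for some \(\Lambda\). Let \(L\to\infty\) and then \(r\to\infty\).
\end{proof}

\section{Pseudolocality}\label{sec:pseudolocality}

\begin{theorem}[Pseudolocality for complete flows]\label{thm:pseudolocality}
For every \(n\ge2\) and \(\alpha>0\) there is \(\eps>0\) with the following property. Let \((M^n,g_t)_{t\in[0,T]}\) be a complete Ricci flow. Suppose that, with respect to \(g_0\),
\[
 R\ge-r^{-2}\ \text{ on }B_0(x_0,r),\qquad
 |\partial\Omega|^n\ge(1-\eps)\,n^n\omega_n\,|\Omega|^{n-1}
\]
for every smooth domain \(\Omega\Subset B_0(x_0,r)\), where \(\omega_n\) is the volume of the Euclidean unit ball. Then
\[
 |\Rm|\le\frac\alpha t\quad\text{on }B_t(x_0,\eps r),\qquad 0<t\le\min\{T,\eps^2r^2\}.
\]
\end{theorem}

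\begin{proof}
See \S\ref{subsec:pseudolocality}.
\end{proof}

The following form is the one used for uniqueness.

\begin{corollary}\label{cor:pseudolocality}
For every \(v>0\) there is \(\eps=\eps(n,v)>0\) such that the following holds on any complete Ricci flow. If \(|\Rm_{g_0}|\le r^{-2}\) on \(B_0(x,r)\) and \(|B_0(x,r)|_{g_0}\ge vr^n\), then \(|\Rm|(x,t)\le1/t\) for \(0<t\le\min\{T,\eps r^2\}\).
\end{corollary}

\begin{proof}
By Cheeger, Gromov and Taylor \cite{CGT}, \(\inj_{g_0}(x)\ge c(n,v)r\). On a ball of radius \(c'(n,v)r\), the metric in normal coordinates is therefore \(C^0\)-close enough to the Euclidean one for Theorem~\ref{thm:pseudolocality} to apply with \(\alpha=1\).
\end{proof}

\section{Strong uniqueness}\label{sec:uniqueness}

\begin{theorem}[Strong uniqueness for bounded curvature]\label{thm:unique-bounded}
Let \((M^n,g_0)\) be complete with \(|\Rm|\le1\). Suppose that its universal cover satisfies
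\begin{equation}\label{eq:inj}
 \inj(x)\ge\frac{c_0}{1+d(x_0,x)}
\end{equation}
for some point \(x_0\) and some \(c_0>0\). Let \((g_t)_{t\in[0,T]}\) be any complete Ricci flow starting at \(g_0\). Then \(|\Rm|\le3\) for \(0\le t\le\min\{T,T_n\}\), where \(T_n>0\) depends only on \(n\). Moreover, \(g_t\) coincides with Shi's solution as long as the latter has bounded curvature.
\end{theorem}

\begin{proof}
See \S\ref{subsec:unique-bounded}.
\end{proof}

\begin{corollary}
In every dimension, a complete Ricci flow starting at the Euclidean metric on \(\R^n\) is static.
\end{corollary}

\begin{remark}
Condition \eqref{eq:inj} holds for homogeneous spaces and for all complete manifolds with \(-1\le\sec\le0\). It also holds for complete manifolds of bounded nonnegative sectional curvature, since their injectivity radius is positive \cite{Sharafutdinov}. Thus Theorem~\ref{thm:unique-bounded} extends Chen's three-dimensional theorem to all dimensions. Our proof uses \eqref{eq:inj} in an essential way, and we do not know whether it can be dropped when \(n\ge4\).
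\end{remark}

The second theorem allows initial metrics of unbounded curvature.

\begin{theorem}[Strong uniqueness for scaling invariant bounds]\label{thm:unique-scaling}
Let \((M^n,\tilde g_t)_{t\in[0,T]}\) be a complete Ricci flow such that, for some \(A<\infty\),
\begin{equation}\label{eq:scaling}
 |\Rm_{\tilde g_t}|\le\frac At,\qquad\inj(\tilde g_t)\ge\frac{\sqrt t}A,\qquad0<t\le T .
\end{equation}
Then every complete Ricci flow \((g_t)_{t\in[0,T]}\) with \(g_0=\tilde g_0\) equals \(\tilde g_t\).
\end{theorem}

\begin{proof}
See \S\ref{subsec:unique-scaling}.
\end{proof}

\begin{remark}
Solutions satisfying \eqref{eq:scaling} exist for a short time from uniformly noncollapsed complete metrics with a lower bound on the Ricci curvature when \(n=3\) \cite{ST}, or with a lower bound on the curvature operator in any dimension \cite{BCRW,Lai}. Lee \cite{Lee} proved uniqueness among complete flows with \(|\Rm|\le C/t\), and he needs no injectivity radius bound. In Theorem~\ref{thm:unique-scaling} the competing flow is only assumed to be complete.
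\end{remark}

\section{Proofs}\label{sec:proofs}

\subsection{The maximum principle and proof of Lemma~\ref{lem:basic}}\label{subsec:max}

We use two statements from \cite[Lemma~8.3]{Perelman}. Neither needs a global curvature bound. Write \(d(x,t)=d_t(x_0,x)\), and suppose that \(\Ric\le(n-1)k\,g_t\) on \(B_t(x_0,r_0)\). Then
\begin{equation}\label{eq:83a}
 \Box d\ge-(n-1)\bigl(\tfrac23kr_0+r_0^{-1}\bigr)\qquad\text{where }d\ge r_0 .
\end{equation}
This holds in the barrier sense: \(d\) is touched from above at the given point by a smooth function that satisfies the inequality there and has gradient of length one. If the Ricci bound also holds on \(B_t(x,r_0)\), then
\begin{equation}\label{eq:83b}
 \partial_td(x,t)\ge-2(n-1)\bigl(\tfrac23kr_0+r_0^{-1}\bigr).
\end{equation}

\begin{lemma}[Exhaustion function]\label{lem:exhaustion}
The function \(d\) is continuous and proper on \(M\times[0,T]\). If \(T\le1\) and \eqref{eq:central} holds, then there is a continuous function \(\rho\) on \(M\times[0,T]\) such that
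\[
 d\le\rho\le d+C(n,\Lambda),\qquad|\nabla\rho|\le1,\qquad\Box\rho\ge0\ \text{ for }t>0\text{ in the barrier sense}.
\]
\end{lemma}

\begin{proof}
The functions \(t\mapsto d_t(x_0,M\setminus\Omega_j)\) depend only on the metrics on the compact sets \(\overline\Omega_j\), so they are continuous. By completeness they increase to \(\infty\) with \(j\), and by Dini's theorem they do so uniformly. Hence, for each \(r\), all \(g_t\)-curves from \(x_0\) of length at most \(r\) lie in one \(\Omega_j\). It follows that \(d\) is proper, and locally Lipschitz.

Choose a smooth convex function \(\chi\) with \(\chi=2\) on \([0,1]\), \(\chi(s)=s\) for \(s\ge3\), and \(\chi''\le1\). By \eqref{eq:83a} with \(r_0=\sqrt t\), we have \(\Box\chi(d)\ge-2n\Lambda t^{-1/2}-1\). Take \(\rho=\chi(d)+(4n\Lambda+2)\sqrt t\).
\end{proof}

After a rescaling, every complete flow has \(T\le1\) and satisfies \eqref{eq:central} for some \(\Lambda\). So such a function \(\rho\) is always available.

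\begin{lemma}[Maximum principles]\label{lem:max}
Let \(z\) be continuous on \(M\times[a,b]\) and smooth for \(t>a\).
\begin{enumerate}
\item[(a)] Let \(\Theta=0\), or let \(\Theta=\exp(\theta(\rho-\lambda)+\theta^2(t-a))\) with \(\theta>0\) and \(\lambda\in\R\). If \(z\) is bounded above, \(\Box z\le0\), and \(z\le\Theta\) at time \(a\), then \(z\le\Theta\) on \(M\times[a,b]\).
\item[(b)] Let \(c,z_0>0\). If \(\Box z\le-cz^2\) wherever \(z>z_0\), and \(z\le z_0\) at time \(a\), then \(z\le z_0\) on \(M\times[a,b]\).
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We have \(\Box\Theta\ge0\) in the barrier sense. For \(\eps>0\), the function \(z-\Theta-\eps(\rho+t)\) attains its maximum, because \(\rho\) is proper. Replacing \(\rho\) by an upper barrier shows that the maximum cannot occur at a time \(t>a\). Let \(\eps\to0\).

(b) Let \(\eta=\zeta(\rho/N)\), where \(\zeta\) is smooth and nonincreasing, equals \(1\) on \([0,1]\) and \(0\) on \([2,\infty)\), and satisfies \(|\zeta'|^2\le C\zeta\). If \(\max\eta z>z_0\), then the maximum occurs at a time \(t>a\). Replacing \(\rho\) by an upper barrier, we find at that point
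\[
 0\le\Box(\eta z)=\eta\,\Box z+z\Bigl(\Box\eta+\frac{2|\nabla\eta|^2}\eta\Bigr)\le-c\eta z^2+\frac{Cz}{N^2}.
\]
Thus \(\eta z\le\max\{z_0,C/(cN^2)\}\) everywhere. Let \(N\to\infty\).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:basic}]
(a) The function \(z=-tR\) vanishes at \(t=0\) and satisfies \(t\,\Box z\le z-\frac2nz^2\). Apply Lemma~\ref{lem:max}(b) with any \(z_0>n/2\).

(b) We have \(P_{s,t}1\le1\). Apply Lemma~\ref{lem:max}(a) to \(1-P_{s,t}1\).

(c) By (b) we may add a constant and assume \(q\ge0\). Then \(q\) dominates the Dirichlet solution on \(\Omega_j\) with initial value \(q(\cdot,s)\). Let \(j\to\infty\).

(d) Write \(\phi\) also for the heat flow, and assume \(|\phi|\le1\). By \eqref{eq:bochner}, the function \(z=(8+\phi^2)|\nabla\phi|^2\) satisfies
\[
 \Box z\le-16|\nabla^2\phi|^2+8|\nabla^2\phi||\nabla\phi|^2-2|\nabla\phi|^4\le-|\nabla\phi|^4\le-z^2/81 .
\]
Apply Lemma~\ref{lem:max}(b).
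\end{proof}

\subsection{Proof of Fisher information monotonicity}\label{subsec:fisher}

\begin{proof}[Proof of Theorem~\ref{thm:fisher}]
Fix \(s\in(0,b)\). On \([s,b]\) the scalar curvature is a supersolution and is bounded below. Lemma~\ref{lem:basic}(c) gives \(\int Ru_s\,dg_s\le\int Ru_b\,dg_b\), so \(Ru_s\) is integrable. The lower bound on \(R\) and the maximum principle for the Dirichlet approximations also show that \(u_s\) is bounded.

Let \(\phi\) be a heat flow on \([s,b]\) with \(\phi(\cdot,s)\in C^\infty_c(M)\), and define \(Q\) by \eqref{eq:Q}.

\begin{claim}\label{claim:Q}
We have \(\int_MQu_s\,dg_s\le\int_MQu_b\,dg_b\).
\end{claim}

\begin{proof}[Proof of Claim~\ref{claim:Q}]
For \(\eps>0\), set \(Q_\eps:=Q+\eps(R-|\nabla\phi|^2)\). By Proposition~\ref{prop:square} and \eqref{eq:bochner},
\[
 \Box Q_\eps\ge2\eps\bigl(|\Ric|^2+|\nabla^2\phi|^2\bigr)\ge\frac{2\eps}n\bigl(R^2+(\Delta\phi)^2\bigr).
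\]
By Lemma~\ref{lem:basic}(d), \(|Q_\eps|\le C(|R|+|\Delta\phi|+1)\) on \(M\times[s,b]\). Hence \(z=-Q_\eps\) satisfies \(\Box z\le-cz^2\) wherever \(z\) is large. At time \(s\) the function \(z\) is bounded above, since \(R\ge-n/(2s)\) and \(\phi\) has compact support. By Lemma~\ref{lem:max}(b), \(Q_\eps\) is bounded below on \(M\times[s,b]\). Lemma~\ref{lem:basic}(c) now gives \(Q_\eps(\cdot,b)\ge P_{s,b}Q_\eps(\cdot,s)\). Integrate against \(u_b\) and let \(\eps\to0\).
\end{proof}

At time \(b\) the density \(u_b=w^2\) has compact support, and
\[
 \int_M\bigl(-2\tau_b\Delta\phi-|\nabla\phi|^2\bigr)w^2
 =\int_M\bigl(4\tau_bw\langle\nabla w,\nabla\phi\rangle-w^2|\nabla\phi|^2\bigr)
 \le4\tau_b^2\int_M|\nabla w|^2 .
\]
So \(\int Qu_b\,dg_b\le E\), where \(E\) denotes the right side of \eqref{eq:fisher}. At time \(s\) we integrate by parts and obtain
\begin{equation}\label{eq:test}
 \tau_s^2\int_MRu_s+\int_M\bigl(2\tau_s\langle\nabla\phi,\nabla u_s\rangle-|\nabla\phi|^2u_s\bigr)-\frac n2\mass\,\tau_s\le E .
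\end{equation}
By approximation, \eqref{eq:test} holds for every compactly supported Lipschitz function \(\phi\). Take \(\phi=\tau_s\eta^2\psi\), where \(\psi=\log^+(u_s/\eps)\) and \(0\le\eta\le1\) is a cutoff function. On \(\{u_s>\eps\}\) we have \(\nabla u_s=u_s\nabla\psi\), and
\begin{align*}
 2\langle\nabla(\eta^2\psi),\nabla\psi\rangle-|\nabla(\eta^2\psi)|^2
 &=(2\eta^2-\eta^4)|\nabla\psi|^2+4\eta\psi(1-\eta^2)\langle\nabla\eta,\nabla\psi\rangle-4\eta^2\psi^2|\nabla\eta|^2\\
 &\ge\eta^2|\nabla\psi|^2-4\psi^2|\nabla\eta|^2 .
\end{align*}
The function \(\psi\) is bounded and \(u_s\) is integrable. Since \(g_s\) is complete, we can let \(\eta\uparrow1\) with \(\sup|\nabla\eta|\to0\). Then let \(\eps\to0\). This proves \eqref{eq:fisher}.

Finally, \eqref{eq:fisher} says that \(\Fcal(u_s)\le n\mass/(2\tau_s)+E/\tau_s^2\). Therefore the left side of \eqref{eq:fisher-integrated} is at most
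\[
 \frac{n\mass}2+\frac E{\tau_b}+\frac{n\mass}2\log\frac{\tau_a}{\tau_b},
\]
which equals the right side.
\end{proof}

\subsection{Proof of the entropy production inequality}\label{subsec:production}

\begin{proof}[Proof of Proposition~\ref{prop:production}]
By Theorem~\ref{thm:fisher} and the lower bound on \(R\), the function \(|\nabla u|^2/u+|R|u\) is integrable on \(M\times[a,b]\). For \(\eps>0\), let \(f=u\log(1+u/\eps)\ge0\). Then
\[
 -\Box^*f=\frac{u+2\eps}{(u+\eps)^2}|\nabla u|^2+\frac{Ru^2}{u+\eps}
 \le\frac{|\nabla u|^2}u+\frac{Ru^2}{u+\eps}.
\]
Let \(H^j\uparrow H\) be the Dirichlet solutions on \(\Omega_j\) with initial value \(H_a\). Their outward normal derivatives are nonpositive, so Green's formula gives
\[
 \frac d{ds}\int_{\Omega_j}fH^j\,dg_s\le-\int_{\Omega_j}H^j\,\Box^*f\,dg_s .
\]
Integrate over \([a,b]\) and let \(j\to\infty\), using dominated convergence. Since \(\int uH\,dg\) has the same value at times \(a\) and \(b\), we may replace \(f\) by \(u\log(u+\eps)\) in the two endpoint terms. Both have compactly supported integrands. Letting \(\eps\to0\) gives \eqref{eq:production}.
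\end{proof}

\subsection{Proof of local entropy monotonicity}\label{subsec:local-entropy}

Let \(\rho\) be the function of Lemma~\ref{lem:exhaustion}. We first carry a test function backward over one short time interval.

\begin{lemma}[One step]\label{lem:step}
Let \(0<a<b\le T\le1\) and \(\sigma=b-a\), and suppose that \(\sigma\le a\) and \(\sigma/2\le\tau\le2\). Let \(w\in C^\infty_c(M)\) satisfy \(\int w^2dg_b=1\) and \(\rho(\cdot,b)\le\lambda\) on its support. For every \(\ell\ge4\) there are \(w'\in C^\infty_c(M)\) and \(\tau'\in[\sigma,\tau+\sigma]\) such that \(\int(w')^2dg_a=1\), \(\rho(\cdot,a)\le\lambda+(\ell+2)\sqrt\sigma\) on the support of \(w'\), and
\[
 \Wcal(g_a,w',\tau')\le\Wcal(g_b,w,\tau)+C(n)\,\sigma^{-1}e^{-\ell/2}.
\]
\end{lemma}

\begin{proof}
Constants \(C\) depend only on \(n\). Put \(\eps=e^{(1-\ell)/2}\le\frac13\) and \(\kappa=n/(2\sigma)\), so that \(R\ge-\kappa\) on \([a,b]\). Choose a smooth function \(\vartheta:M\to[0,\pi/2]\) with \(|\nabla\vartheta|_{g_a}\le\sigma^{-1/2}\) and
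\[
 \vartheta=0\ \text{ where }\rho(\cdot,a)\le\lambda+\ell\sqrt\sigma,\qquad
 \vartheta=\frac\pi2\ \text{ where }\rho(\cdot,a)\ge\lambda+(\ell+2)\sqrt\sigma .
\]
Let \(H_s=P_{a,s}(\cos^2\vartheta)\). The three functions \(1-H\), \(\sigma|\nabla H|^2\) and \(\sigma P_{a,s}|\nabla\vartheta|^2\) are bounded subsolutions. At time \(a\) they are at most \(1\), and they vanish where \(\rho\le\lambda+\ell\sqrt\sigma\). By Lemma~\ref{lem:max}(a), each is at most \(\exp\bigl((\rho-\lambda)/\sqrt\sigma-\ell+(s-a)/\sigma\bigr)\). Hence
\begin{equation}\label{eq:leak}
 1-H_b,\quad\sigma|\nabla H_b|^2,\quad\sigma P_{a,b}|\nabla\vartheta|^2\ \le\ \eps^2\qquad\text{on the support of }w .
\end{equation}

Let \(u\) be the conjugate heat flow of \(u_b=w^2/H_b\), and set \(w'=\sqrt{u_a}\cos\vartheta\). At all times \(\int uH\,dg=1\), so \(w'\) is normalized. By \eqref{eq:leak},
\begin{equation}\label{eq:leak-mass}
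 \int_Mu(1-H)\,dg=\mass-1\le2\eps^2,\qquad
 \int_M|\nabla\vartheta|^2u_a\,dg_a\le\frac{2\eps^2}\sigma .
\end{equation}
We compare the terms of \(\Wcal\) in three steps.

First, at time \(a\),
\[
 \Fcal(u_a\cos^2\vartheta)+\Fcal(u_a\sin^2\vartheta)=\Fcal(u_a)+4\int_M|\nabla\vartheta|^2u_a,
\]
and \(\Fcal(u_a\sin^2\vartheta)\ge-\kappa(\mass-1)\). Thus
\begin{equation}\label{eq:step1}
 \Fcal\bigl((w')^2\bigr)\le\Fcal(u_a)+C\eps^2/\sigma .
\end{equation}

Second, since \(0\le H\le1\) and \(R\ge-\kappa\), the inner integral on the right of \eqref{eq:production} is at most \(\Fcal(u_s)+\kappa(\mass-1)\). Moreover \(-H_a\log H_a\le1-H_a\) and \(\log u_b\ge\log w^2\) on the support of \(w\). So Proposition~\ref{prop:production} and \eqref{eq:leak-mass} give
\begin{equation}\label{eq:step2}
 -\int_M(w')^2\log(w')^2\,dg_a\le-\int_Mw^2\log w^2\,dg_b+\int_a^b\Fcal(u_s)\,ds+C\eps^2 .
\end{equation}

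Third, on the support of \(w\) we have \(H_b^{-1}\le1+\eps\), and by \eqref{eq:leak}
\[
 \bigl|\nabla(wH_b^{-1/2})\bigr|^2
 \le(1+\eps)\frac{|\nabla w|^2}{H_b}+(1+\eps^{-1})\frac{w^2|\nabla H_b|^2}{4H_b^3}
 \le(1+3\eps)|\nabla w|^2+\frac{C\eps}\sigma w^2 .
\]
Also \((R+\kappa)u_b\le(1+3\eps)(R+\kappa)w^2\). Therefore
\begin{equation}\label{eq:step3}
 \Fcal(u_b)\le(1+3\eps)\Fcal(w^2)+C\eps/\sigma .
\end{equation}

Now apply \eqref{eq:fisher-integrated} with \(\tau_b=\tau/(1+3\eps)\), and let \(\tau'=\tau_a=\tau_b+\sigma\). Then \(\tau'\le3\) and \(\tau'/\tau_b\le5\), so replacing \(\mass\) by \(1\) in \eqref{eq:fisher-integrated} costs at most \(C\eps^2\). Together with \eqref{eq:step1}--\eqref{eq:step3}, this yields
\[
 \Wcal(g_a,w',\tau')\le\tau\Fcal(w^2)-\int_Mw^2\log w^2\,dg_b-\frac n2\log(4\pi\tau_b)-n+\frac{C\eps}\sigma .
\]
Since \(\log(\tau/\tau_b)\le3\eps\), the lemma follows.
\end{proof}

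\begin{proof}[Proof of Theorem~\ref{thm:local-entropy}]
Let \(w_0\) be a normalized test function supported in \(B_t(x_0,r)\), and let \(\tau_0\in(0,\tau]\). Choose \(J\ge2\) with \(2^{-J}t\le2\tau_0\). Starting at time \(t\), move backward through intervals of lengths
\[
 2^{-J}t,\ \ 2^{-J}t,\ \ 2^{-J+1}t,\ \dots,\ \ t/4,
\]
which brings us to time \(t/2\), and then through intervals of lengths \(t/4,t/8,\dots\). Denote the lengths by \(\sigma_k\) and the left endpoints by \(a_k\downarrow0\). Then \(\sigma_k\le a_k\) and \(\sigma_{k+1}\le2\sigma_k\), and each length occurs at most three times.

Fix \(L'\ge4\), and apply Lemma~\ref{lem:step} successively with \(\ell=L'\sigma_k^{-1/4}\). This is allowed because each step returns a scale \(\tau_k\) with \(\sigma_{k+1}/2\le\sigma_k\le\tau_k\le\tau+t\le2\). We have
\[
 \sum_k(L'\sigma_k^{-1/4}+2)\sqrt{\sigma_k}\le CL',\qquad
 \sum_k\sigma_k^{-1}e^{-L'\sigma_k^{-1/4}/2}\le Ce^{-L'/4}.
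\]
So we obtain normalized functions \(w_k\) supported in \(B_{a_k}(x_0,r+CL')\) such that
\[
 \Wcal(g_{a_k},w_k,\tau_k)\le\Wcal(g_t,w_0,\tau_0)+Ce^{-L'/4}.
\]
By Lemma~\ref{lem:exhaustion}, for large \(k\) the supports lie in the precompact ball \(B_0(x_0,r+CL'+1)\), on which \(g_{a_k}\to g_0\) smoothly. The functions \(\hat w_k=w_k(dg_{a_k}/dg_0)^{1/2}\) are normalized for \(g_0\). For suitable positive \(\eps_k\to0\) they satisfy \(\Fcal_{g_0}(\hat w_k^2)\le(1+\eps_k)\Fcal_{g_{a_k}}(w_k^2)+\eps_k\), and hence
\[
 \Wcal\bigl(g_0,\hat w_k,\tau_k/(1+\eps_k)\bigr)\le\Wcal(g_{a_k},w_k,\tau_k)+o(1).
\]
Let \(k\to\infty\), take the infimum over \(w_0\) and \(\tau_0\), and put \(L=CL'+1\).
\end{proof}

\subsection{Proof of pseudolocality}\label{subsec:pseudolocality}

We use the following rigidity theorem \cite[\S4]{WangA}: \emph{a complete manifold of bounded curvature with \(\bnu(M,g,\tau)\ge0\) for some \(\tau>0\) is flat.} It concerns only flows of bounded curvature. Indeed, run Shi's flow for a short time \(t_1\le\tau\). Perelman's entropy of a heat kernel based at time \(t_1\) is monotone \cite{CTY}, is nonnegative at time \(0\), and tends to \(0\) at time \(t_1\). So the flow is a shrinking soliton with singular time \(t_1\), and its curvature can stay bounded only if it vanishes.

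\begin{lemma}[\(\eps\)-regularity]\label{lem:regularity}
For every \(\alpha\in(0,1]\) there are \(\delta>0\) and \(A<\infty\), depending only on \(n\) and \(\alpha\), with the following property. If \(T\le1\) and \(\bnu(B_t(x_0,A),g_t,1)\ge-\delta\) for all \(t\in(0,T]\), then \(t|\Rm|<\alpha\) wherever \(d\le1\).
\end{lemma}

\begin{proof}
We follow Perelman's point selection \cite[\S10]{Perelman}. Let \(N\) be large, put \(A=1+3N\alpha^{-1/2}\) and \(\delta=1/N\), and suppose that the conclusion fails. Call a point \emph{bad} if \(t|\Rm|\ge\alpha\) there. Start at a bad point \((\bar x,\bar t)\) with \(d\le1\), and write \(k=|\Rm|(\bar x,\bar t)\ge\alpha\). If the set
\begin{equation}\label{eq:selection}
 \bigl\{(x,t):t\le\bar t,\ d(x,t)\le d(\bar x,\bar t)+Nk^{-1/2}\bigr\}
\end{equation}
contains a bad point with \(|\Rm|>4k\), move to that point and repeat. All the points chosen lie in the compact set \(\{d\le1+2N\alpha^{-1/2}\}\), so the process stops.

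At the final point, \(|\Rm|\le4k\) on the part of \eqref{eq:selection} where \(t\ge\bar t-\alpha/(2k)\). Indeed, such times satisfy \(t\ge\bar t/2\), so a point that is not bad has \(|\Rm|<2k\). Now follow a point of \(B:=B_{\bar t}(\bar x,\frac12Nk^{-1/2})\) backward through this time interval. By \eqref{eq:83b} with \(r_0=k^{-1/2}\), the function \(d\) increases by at most \(C(n)k^{-1/2}\) as long as \(d\le d(\bar x,\bar t)+(N-1)k^{-1/2}\). For large \(N\) this condition therefore persists, and
\[
 |\Rm|\le4k\qquad\text{on }B\times[\bar t-\alpha/(2k),\bar t].
\]

Since \(B\subset B_{\bar t}(x_0,A)\), we have \(\bnu(B,kg_{\bar t},\alpha)\ge-1/N\). Together with the curvature bound, this gives a uniform lower bound for the volume of the unit ball of \(kg_{\bar t}\) about \(\bar x\) \cite[\S4]{Perelman}. Shi's local estimates bound all derivatives of the curvature. If the conclusion failed for arbitrarily large \(N\), a subsequence of the pointed manifolds \((M,kg_{\bar t},\bar x)\) would converge smoothly to a complete manifold with \(|\Rm|\le4\), with \(|\Rm|=1\) at the base point, and with \(\bnu(\cdot,\cdot,\alpha)\ge0\). This contradicts the rigidity theorem.
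\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pseudolocality}]
Assume \(\alpha\le1\), and let \(\delta,A\) be given by Lemma~\ref{lem:regularity}. Rescale so that \(\eps r=1\), and restrict to \(T\le1\). By the isoperimetric hypothesis, the Euclidean rearrangement \(w^*\) of a test function on \(B_0(x_0,1/\eps)\) satisfies \(\int|\nabla w|^2\ge(1-\eps)^{2/n}\int|\nabla w^*|^2\). The Euclidean logarithmic Sobolev inequality and \(R\ge-\eps^2\) then give
\[
 \bnu\bigl(B_0(x_0,1/\eps),g_0,2\bigr)\ge\log(1-\eps)-2\eps^2 .
\]

Suppose that the set \(\{d\le1,\ t|\Rm|\ge\alpha\}\) is nonempty. It is compact, so it has a first time \(t_1>0\). On \([0,t_1]\), condition \eqref{eq:central} holds with \(\Lambda=1\). Apply Theorem~\ref{thm:local-entropy} with radius \(A\) and \(L=\eps^{-1}-A\). If \(\eps=\eps(n,\alpha)\) is small, it gives \(\bnu(B_t(x_0,A),g_t,1)\ge-\delta\) for all \(t\in(0,t_1]\). Lemma~\ref{lem:regularity} on \([0,t_1]\) now contradicts the choice of \(t_1\).
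\end{proof}

\subsection{Proof of strong uniqueness for bounded curvature}\label{subsec:unique-bounded}

\begin{proof}[Proof of Theorem~\ref{thm:unique-bounded}]
We lift the flow to the universal cover, and write \(B(x,r)\) for the balls of \(g_0\).

\begin{claim}\label{claim:extend}
There are positive constants \(C_1(n)\), \(T_0(n)\) and \(c_1(n,c_0)\) with the following property. Let \(r\ge3\), \(0<\sigma\le\min\{t,c_1r^{-2}\}\) and \(t+\sigma\le\min\{T,T_0\}\). If \(|\Rm|\le k\le3\) on \(B(x_0,r)\times[0,t]\), then
\[
 |\Rm|\le k+C_1\sigma\qquad\text{on }B\bigl(x_0,r-C_1\sqrt\sigma\log(1/\sigma)\bigr)\times[0,t+\sigma].
\]
\end{claim}

\begin{proof}[Proof of Claim~\ref{claim:extend}]
Constants \(C\) depend only on \(n\). Choose \(T_0\) so that \(\frac12g_0\le g_s\le2g_0\) on \(B(x_0,r)\times[0,t]\). Let \(\varrho\le\min\{\frac12,c_0/(1+r)\}\) and \(x\in B(x_0,r-2\varrho)\). By \eqref{eq:inj}, the ball \(B_{t-\sigma}(x,\varrho)\) has volume at least \(v(n)\varrho^n\), and \(|\Rm|\le\varrho^{-2}\) on it. If \(c_1\) is small, we may take \(\varrho^2=2\sigma/\eps(n,v(n))\), with \(\eps\) as in Corollary~\ref{cor:pseudolocality}. Applying that corollary to the flow starting at time \(t-\sigma\), we obtain
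\begin{equation}\label{eq:crude}
 |\Rm|\le\sigma^{-1}\qquad\text{on }B(x_0,r-C\sqrt\sigma)\times[t,t+\sigma].
\end{equation}
On this set the metrics are therefore \(C\)-equivalent to \(g_0\).

We now improve \eqref{eq:crude}. Put \(\ell=2\log(1/\sigma)\), and fix \(x\in B(x_0,r-C\ell\sqrt\sigma)\) with \(C\) large. Consider the rescaled flow \(\sigma^{-1}g_{t+\sigma s}\), \(s\in[0,1]\). It satisfies \eqref{eq:central} at the base point \(x\) with \(\Lambda=1\); let \(\rho\) be the corresponding function of Lemma~\ref{lem:exhaustion}. The compact set \(\{\rho\le\ell\}\) lies in the region \eqref{eq:crude}, so the rescaled curvature satisfies \(|\Rm|\le1\) on it.

Wherever \(\Rm\ne0\), we have \(\Box|\Rm|\le c_n|\Rm|^2\). Let \(y\) solve \(y'=c_ny^2\) with \(y(0)=k\sigma\), so that \(y\le k\sigma+C\sigma^2\le1\) on \([0,1]\). On \(\{\rho\le\ell\}\), the function \(z=e^{-2c_ns}(|\Rm|-y)\) is at most \(1\), is nonpositive at \(s=0\), and satisfies \(\Box z\le0\) wherever it is positive. Comparison with the strict supersolution \(e^{\rho-\ell+2s}\) gives \(z(x,s)\le Ce^{-\ell}=C\sigma^2\). In the original scale, \(|\Rm|\le k+C\sigma\) on \(\{x\}\times[t,t+\sigma]\).
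\end{proof}

Let \(T_n=\min\{T_0,1/C_1\}\) and \(T'=\min\{T,T_n\}\). Fix a large radius \(r_0\). By smoothness there is \(t_0\in(0,T')\) such that \(|\Rm|\le2\) on \(B(x_0,r_0)\times[0,t_0]\). As long as \(r_j\ge3\) and \(t_j<T'\), set
\[
 \sigma_j=\min\{t_j,\ c_1r_j^{-2},\ T'-t_j\},\qquad
 t_{j+1}=t_j+\sigma_j,\qquad
 r_{j+1}=r_j-C_1\sqrt{\sigma_j}\log(1/\sigma_j).
\]
By Claim~\ref{claim:extend}, \(|\Rm|\le2+C_1t_j\le3\) on \(B(x_0,r_j)\times[0,t_j]\).

We may assume that \(c_1\) is so small that \(r_j-r_{j+1}\le1\). In the steps with \(\sigma_j=t_j\) the time doubles. These steps, together with the last one, reduce the radius by at most \(C(n)\) in total. In every other step \(\sigma_j=c_1r_j^{-2}\), so
\[
 r_j-r_{j+1}\le C(n,c_0)\,\sigma_j\,r_j\log r_j .
\]
Hence \(\log\log r_j\) decreases by at most \(C(n,c_0)\) during the whole process. If \(r_0\) is large, the process therefore reaches \(T'\) after finitely many steps, and the final radius tends to infinity with \(r_0\). This proves that \(|\Rm|\le3\) on \(M\times[0,T']\).

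By the theorem of Chen and Zhu \cite{ChenZhu}, two complete Ricci flows of bounded curvature with the same initial metric coincide. So \(g_t\) agrees with Shi's solution for a short time. While Shi's solution has bounded curvature, its metrics are equivalent to \(g_0\), and by \cite{CGT} they satisfy \eqref{eq:inj} with a smaller constant. After rescaling, the argument can thus be restarted at any such time up to which the two flows agree. The set of these times is open and closed, which completes the proof.
\end{proof}

\subsection{Proof of strong uniqueness for scaling invariant bounds}\label{subsec:unique-scaling}

We combine pseudolocality with Kotschwar's energy method \cite{Kotschwar}. Tildes refer to \(\tilde g_t\). Constants depend only on \(n\) and \(A\), and norms are taken with respect to \(\tilde g_t\). Regarding the curvature as a \((3,1)\)-tensor, set
\[
 h=g-\tilde g,\qquad G=\Gamma-\tilde\Gamma,\qquad S=\Rm-\widetilde{\Rm},\qquad
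 S_1=\nabla\Rm-\tilde\nabla\widetilde{\Rm},
\]
\[
 D=|h|+t^{1/2}|G|+t|S|,\qquad
 E(x,t)^2=t^{-n/2}\int_{\tilde B_t(x,\sqrt t)}D^2\,d\tilde g_t .
\]
Note that \(S_1=\nabla S+G*\widetilde{\Rm}\). By Shi's estimates, \(|\tilde\nabla^j\widetilde{\Rm}|\le C_jt^{-1-j/2}\).

\begin{lemma}\label{lem:energy}
There are constants \(c,\theta\in(0,1)\) and \(C\) with the following property. Let \(\eps\in(0,\frac12]\), \(0<(1+c)t\le T\), and \(U=\tilde B_t(x,C\sqrt t\log(1/\eps))\). Suppose that \(D\le\frac12\) on \(U\times[(1-c)t,t]\) and that \(E(\cdot,t)\le\eps\) on \(U\). Then, at \((x,s)\) for every \(s\in[t,(1+c)t]\),
\[
 C^{-1}\tilde g\le g\le C\tilde g,\qquad E\le C\eps,\qquad s|S|+s^{3/2}|S_1|\le C\eps^\theta .
\]
\end{lemma}

\begin{proof}
Rescale so that \(t=1\). Let \(C_2\) be such that \(\tilde B_s(x,\sqrt s)\subset\tilde B_1(x,C_2)\) for \(1\le s\le2\), and put \(\ell=\log(1/\eps)+C_2+1\) and \(U'=\tilde B_1(x,\ell)\). If \(C\) is large, \(U'\) lies well inside \(U\).

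On \(U\), the metric \(g_{1-c}\) has bounded curvature and is equivalent to the noncollapsed metric \(\tilde g_{1-c}\), with constants independent of \(c\le\frac12\). If \(c\) is small, Corollary~\ref{cor:pseudolocality} bounds the curvature of \(g\) up to time \(1+c\) on a neighborhood of \(U'\) of definite size. So on \(U'\times[1,1+c]\) the two metrics are equivalent, and Shi's local estimates bound \(\nabla^j\Rm\) for \(j\le3\). The tensor \(G\) is bounded there as well, because it is bounded at time \(1\) and
\begin{equation}\label{eq:ODE}
 |\partial_sh|\le C|S|,\qquad|\partial_sG|\le C\bigl(|S_1|+s^{-3/2}|h|\bigr).
\end{equation}

Let \(\mathcal D^2=|h|_g^2+|G|_g^2+|S|_g^2\), which is comparable to \(D^2\) on this set. Subtracting the evolution equations of the two curvature tensors gives, as in \cite{Kotschwar},
\[
 \bigl|\partial_sS-\Delta S-\operatorname{div}X\bigr|\le C\mathcal D,\qquad
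 X^a:=g^{ab}\nabla_b\widetilde{\Rm}-\tilde g^{ab}\tilde\nabla_b\widetilde{\Rm},\qquad
 |X|\le C\mathcal D .
\]
Combine this with \eqref{eq:ODE} and integrate by parts. For a time-independent Lipschitz function \(\eta\) that vanishes outside \(U'\), we obtain
\begin{equation}\label{eq:energy}
 \frac d{ds}\int_M\eta^2\mathcal D^2\,dg_s+\int_M\eta^2|\nabla S|_g^2\,dg_s
 \le C\int_M\bigl(\eta^2+|\nabla\eta|^2\bigr)\mathcal D^2\,dg_s .
\end{equation}
Take \(\eta=(e^{-\beta\tilde d_1(x,\cdot)}-e^{-\beta\ell})_+\). Here \(\beta\ge1\) is so large that, by volume comparison, each ball \(\tilde B_1(x,\varrho)\) has volume at most \(Ce^{\beta\varrho}\) and is covered by \(Ce^{\beta\varrho}\) unit balls centered in it. The hypothesis on \(E\) then gives \(\int\eta^2\mathcal D^2\le C\eps^2\) at time \(1\). Since \(|\nabla\eta|\le C(\eta+e^{-\beta\ell})\) on \(U'\) and \(\mathcal D\) is bounded there, the right side of \eqref{eq:energy} is at most \(C\int\eta^2\mathcal D^2+C\eps^2\). Gronwall's inequality yields
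\[
 \sup_{1\le s\le1+c}\int_{\tilde B_1(x,C_2)}D^2+\int_1^{1+c}\!\!\int_{\tilde B_1(x,C_2)}|S_1|^2\le C\eps^2 .
\]
This proves the bound on \(E\). Finally, the bounds on \(G\) and \(\nabla^j\Rm\) show that \(|S|\) and \(|S_1|\) are uniformly Lipschitz in space and time on this noncollapsed cylinder. Their \(L^2\) bounds therefore imply the pointwise bound, with \(\theta=2/(n+3)\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:unique-scaling}]
Fix \(t_*\in(0,T]\), \(x_0\in M\), a small \(\delta>0\), and a large \(r\). Set
\[
 t_j=(1+c)^{-j}t_*,\qquad\eps_j=\delta\,(t_j/t_*)^N,
\]
where \(N=N(n,A)\) is chosen below. By \eqref{eq:83b} and \eqref{eq:scaling}, \(\tilde d_{t_j}\le\tilde d_{t_{j-1}}+C\sqrt{t_j}\).

All time derivatives of a Ricci flow at \(t=0\) are determined by its initial metric. Hence \(D\) vanishes to infinite order at \(t=0\), uniformly on compact sets. By Lemma~\ref{lem:exhaustion}, we can choose \(J\) so large that \(D(\cdot,s)\le\delta(s/t_*)^N\) for all \(s\le t_J\), and \(E(\cdot,t_J)\le\eps_J\), on \(U_J:=\tilde B_{t_J}(x_0,r)\). Define
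\[
 r_J=r,\qquad r_{j-1}=r_j-C_3\sqrt{t_j}\log(1/\eps_j),\qquad U_j=\tilde B_{t_j}(x_0,r_j).
\]
For \(C_3\) large and \(x\in U_{j-1}\), the ball \(U\) of Lemma~\ref{lem:energy} with \(t=t_j\) and \(\eps=\eps_j\) lies in \(U_j\). In particular \(U_{j-1}\subset U_j\). We show by downward induction on \(j\) that
\begin{equation}\label{eq:induction}
 E(\cdot,t_j)\le\eps_j\ \text{ on }U_j,\qquad
 D\le C_4\delta^\theta\le\tfrac12\ \text{ on }U_j\times(0,t_j],
\end{equation}
where \(C_4=C_4(n,A)\).

This holds for \(j=J\). Suppose that it holds for \(J,\dots,j\), and let \(x\in U_{j-1}\). Lemma~\ref{lem:energy} gives \(E(x,t_{j-1})\le C\eps_j\le\eps_{j-1}\), provided that \((1+c)^N\ge C\). The lemma applies at \(x\) in all the earlier steps too. So for \(t_J\le s\le t_{j-1}\) the two metrics are \(C\)-equivalent at \((x,s)\), and
\[
 s|S|+s^{3/2}|S_1|\le C\delta^\theta(s/t_*)^{N\theta}.
\]
By \eqref{eq:ODE}, which is scale invariant, and \eqref{eq:scaling}, the function \(Y(s)=(|h|+s^{1/2}|G|)(x,s)\) satisfies
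\[
 sY'\le CY+C\delta^\theta(s/t_*)^{N\theta},\qquad Y(t_J)\le\delta^\theta(t_J/t_*)^{N\theta}.
\]
Choose \(N\) so that also \(N\theta\ge C+1\). Then \(Y\le C\delta^\theta(s/t_*)^{N\theta}\), which completes the induction for small \(\delta\).

The total loss of radius is at most \(C_3\sum_{j\ge1}\sqrt{t_j}\log(1/\eps_j)\). This sum is finite and does not depend on \(r\) or \(J\). Letting \(r\to\infty\) in \eqref{eq:induction} with \(j=0\), we find that \(|g_{t_*}-\tilde g_{t_*}|\le C_4\delta^\theta\) on all of \(M\). Since \(\delta\) is arbitrary, \(g_{t_*}=\tilde g_{t_*}\).
\end{proof}

\end{document}
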